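\documentclass[11pt,a4paper]{article}

\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[round]{natbib}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{citedtheorem}[lemma]{Theorem}
\newtheorem*{againMain}{Theorem~\ref{thm:main}}
\newtheorem*{againSlow}{Theorem~\ref{thm:slow}}
\newtheorem*{againFast}{Theorem~\ref{thm:fast}}
\newtheorem*{againCrit}{Theorem~\ref{thm:crit}}
\newtheorem*{againSelf}{Theorem~\ref{thm:self}}

\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{notation}{Notation}

\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cantor}{\mathcal{C}}
\newcommand{\Sob}{\mathcal{S}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\eps}{\varepsilon}
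\DeclareMathOperator{\Exact}{Exact}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title{On the Exact Order of Approximation\\ of Numbers in Cantor Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

How precisely can one prescribe the rational approximations of a number whose ternary expansion
omits the digit $1$? Without the restriction on digits the answer is classical. Let $\psi$ be
non-increasing with $q^2\psi(q)\to0$. \citet{Jar31} constructed numbers $\xi$ of \emph{exact order}
$\psi$: the inequality $|\xi-p/q|<\psi(q)$ has infinitely many solutions, but only finitely many
remain when $\psi$ is replaced by $c\psi$ for any $c<1$. \citet{Bug03} and \citet{BugMor11} showed
that these numbers form a set of Hausdorff dimension $2/\lambda$, where $\lambda$ is the lower order
of $1/\psi$. For vectors and matrices, see \citet{BanSax23} and \citet{HeLiWan26}.

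\citet{Mah84} asked how well the elements of the middle-third Cantor set $\Cantor$ can be
approximated by rationals. \citet{LSV07} proved that those with irrationality exponent at least
$\lambda$ form a set of dimension at least $s/\lambda$, where $s=\log2/\log3$. \citet{Bug08} proved
that every exponent $\lambda\ge2$ occurs in $\Cantor$. More precisely, if $q^2\psi(q)$ is
non-increasing and tends to $0$, and $c<1/3$, he found numbers in $\Cantor$ that are approximable to
order $\psi$ and not to order $c\psi$. This is the closest earlier result. It fixes the order only
up to a factor of $3$, under an additional monotonicity assumption. To our knowledge, whether
Jarn\'ik's theorem holds inside $\Cantor$ has remained open.

Theorem~\ref{thm:main} shows that it does, for every function that Jarn\'ik's theorem allows. We
deduce it from two results that also bound the dimension. Theorem~\ref{thm:slow} treats $\lambda$
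close to $2$, and shows that the numbers of exact order $\psi$ in $\Cantor$ then form a set of
dimension exactly $s+2/\lambda-1$. Theorem~\ref{thm:fast} treats every $\lambda>2$, and gives the
lower bound $s/\lambda$. These are the two terms in a conjecture of \citet{BugDur16}, according to
which the elements of $\Cantor$ with irrationality exponent at least $\lambda$ form a set of
dimension $\max\{s+2/\lambda-1,\,s/\lambda\}$. For that larger set and small exponents, the
corresponding formula was proved by \citet{Yu21} for sufficiently thick missing-digit sets, and by
\citet{HeLia26} for strongly irreducible self-similar sets in dimension at least two.

The answer depends on the Cantor set. Theorem~\ref{thm:crit} shows that a missing-digit set $K$ in
a prime base contains numbers of every exact order if and only if $K-K$ is a neighborhood of~$0$.
No such obstruction arises when $\lambda=2$. In that case, by Theorem~\ref{thm:self}, the numbers of
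exact order $\psi$ have full dimension in every self-similar subset of the line.

The difficulty lies in the gaps of $\Cantor$. The distance from an endpoint $p/3^n$ to a point of
$\Cantor$ never lies between $3^{-k}$ and $2\cdot3^{-k}$ when $k>n$, so the endpoints cannot realize
an arbitrary value of~$\psi$. We need other fractions, at the right distance from the set, and we
must know that they have no unwanted good approximations of their own. When $\lambda>2$ we use
fractions in $\Cantor$ whose period contains every block of a given length. Rotating the period
changes the available distances and preserves the denominator. A congruence argument then shows that
a positive proportion of the preperiods are suitable. When $\lambda$ is close to $2$ we find the
fractions with the equidistribution theorem of \citet{BHZ24}. Both counts hold in an arbitrarily small
cylinder of the Cantor set, so they can be iterated. Constructions by stages that rest on counts of
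this local kind are used for normal numbers by \citet{Sch61} and \citet{BecSla14}.

\section{Theorems}

\begin{notation}
A \emph{fraction} is a rational number $p/q$ written in lowest terms with $q\ge1$. We write $\dim$
for Hausdorff dimension and $\#D$ for the number of elements of $D$. For $K\subseteq\R$, the set
$K-K$ consists of the differences of two elements of $K$.
\end{notation}

\begin{definition}
An \emph{approximation function} is a non-increasing function $\psi$ from the positive integers to
the positive reals such that $q^2\psi(q)\to0$. We put
\[
\lambda(\psi)=\liminf_{q\to\infty}\frac{-\log\psi(q)}{\log q}\in[2,\infty].
\]
Let $W(\psi)$ be the set of real $\xi$ such that $|\xi-p/q|<\psi(q)$ for infinitely many fractions
$p/q$, and let
\[
\Exact(\psi)=W(\psi)\setminus\bigcup_{0<c<1}W(c\psi).
\]
\end{definition}

Since $\psi$ decreases to $0$, admitting unreduced pairs $(p,q)$ would give the same set
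$\Exact(\psi)$.

\begin{theorem}\label{thm:main}
For every approximation function $\psi$, the middle-third Cantor set $\Cantor$ contains uncountably
many elements of $\Exact(\psi)$. Moreover, with $s=\log2/\log3$ and $\lambda=\lambda(\psi)$, the
dimension of $\Cantor\cap\Exact(\psi)$ is at least $s/\lambda$, and it equals $s+2/\lambda-1$ when
$\lambda$ is less than an absolute constant $\lambda_0>2$.
\end{theorem}

The two results behind Theorem~\ref{thm:main} apply to other Cantor sets as well.

\begin{definition}
A \emph{digit system} $(b,D)$ consists of a real number $b\ge2$ and a set $D\subseteq[0,b-1]$ with
at least two elements, any two of which differ by at least $1$. Its Cantor set is
\[
K(b,D)=\Bigl\{\sum_{i\ge1}d_ib^{-i}:d_i\in D\Bigr\},
\]
which has dimension $s=\log\#D/\log b$. The system is \emph{prime} if $b$ is a prime number and $D$
consists of integers.
\end{definition}

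\begin{theorem}\label{thm:slow}
For every digit system, with Cantor set $K$ of dimension $s$, there is $\lambda_0>2$ such that every
approximation function $\psi$ with $\lambda(\psi)<\lambda_0$ satisfies
\[
\dim\bigl(K\cap\Exact(\psi)\bigr)=s+\frac{2}{\lambda(\psi)}-1 .
\]
\end{theorem}

\begin{theorem}\label{thm:fast}
Let $K$, of dimension $s$, be the Cantor set of a prime digit system, and suppose that $K-K$ is a
neighborhood of $0$. For every approximation function $\psi$ with $2<\lambda(\psi)\le\infty$, the set
$K\cap\Exact(\psi)$ is uncountable and has dimension at least $s/\lambda(\psi)$.
\end{theorem}

\begin{remark}
We do not compute $\lambda_0$, and for finite $\lambda\ge\lambda_0$ we obtain only a lower bound on
the dimension. For $\Cantor$, the conjecture of \citet{BugDur16} would imply that the bound
$s/\lambda$ is an equality whenever $\lambda\ge(2-s)/(1-s)=3.70\ldots$
\end{remark}

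The hypothesis on $K-K$ cannot be dropped. It characterizes the sets in which Jarn\'ik's theorem
holds.

\begin{theorem}\label{thm:crit}
The Cantor set $K$ of a prime digit system meets $\Exact(\psi)$ for every approximation function
$\psi$ if and only if $K-K$ is a neighborhood of $0$.
\end{theorem}

\begin{remark}
In base $5$, the digits $\{0,2,4\}$ give $K-K=[-1,1]$, so every exact order occurs. The digits
$\{0,1\}$ give a difference set of dimension $\log3/\log5<1$, so some exact order is missing.
\end{remark}

Our last result needs no arithmetic structure. A \emph{self-similar set} is the attractor of finitely
many contracting similarities of $\R$. No separation condition is assumed.

\begin{theorem}\label{thm:self}
If $K$ is a self-similar set with more than one point and $\psi$ is an approximation function with
$\lambda(\psi)=2$, then $\dim(K\cap\Exact(\psi))=\dim K$.
\end{theorem}

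\section{Lemmas}

\begin{notation}
Fix a digit system $(b,D)$, with Cantor set $K$ of dimension $s$. Thus $\#D=b^s$. A \emph{word} is a
finite sequence $w=d_1\dots d_n$ of elements of $D$, and $|w|=n$ is its length. We put
\[
x_w=\sum_{i\le n}d_ib^{-i},\qquad I_w=[x_w,x_w+b^{-n}],\qquad K_w=x_w+b^{-n}K\subseteq I_w .
\]
The intervals $I_w$ for words of one length have disjoint interiors, and $I_u\subseteq I_w$ when $u$
extends~$w$. Let $\mu_w$ be the distribution of the point of $K_w$ obtained by continuing $w$ with
independent uniform digits, and write $\mu$ for $\mu_w$ when $w$ is empty. Constants implied by $\ll$
and $O(\cdot)$ may always depend on the digit system.
\end{notation}

\subsection{On Fractions Near a Cantor Set}

The two lemmas of this subsection are standard consequences of the spacing of fractions. The first
is the argument of \citet{Wei01}. The second is the construction of badly approximable points used by
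\citet{KleWei05} and \citet{KTV06}.

\begin{lemma}\label{lem:near}
Let $w$ be a word, $Q>0$ and $0<\gamma\le1$. The set of $\xi$ such that $|\xi-p/q|\le\gamma Q^{-2}$
for some fraction with $Q\le q<2Q$ has $\mu_w$-measure $\ll\gamma^s\max\{1,b^{|w|}/Q^2\}^s$.
\end{lemma}

\begin{proof}
An interval of length at most $b^{-i}$ meets at most three intervals $I_u$ with $|u|=i$. Hence an
interval of length $\ell$ has $\mu$-measure $\ll\ell^s$, and so $\mu_u$-measure $\ll(b^{|u|}\ell)^s$.

Let $j$ be the least integer with $j\ge|w|$ and $b^j\ge Q^2$. Then
$b^j/Q^2\le b\max\{1,b^{|w|}/Q^2\}$. Let $u$ be an extension of $w$ of length $j$. The fractions in
question are more than $Q^{-2}/4$ apart, so at most $13$ of them lie within $Q^{-2}$ of $I_u$. Each
accounts for $\mu_u$-measure $\ll(\gamma b^j/Q^2)^s$. Finally, $\mu_w$ is the average of the measures
$\mu_u$.
\end{proof}

\begin{definition}
Fix an integer $m$ with $(\#D)^m\ge5$. The \emph{children} of a word $u$ are its extensions of
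length $|u|+m$. A child $u'$ is \emph{safe} if $I_{u'}$ is at distance at least $b^{-|u'|}$ from every
fraction $p/q$ with $4q^2\le b^{|u|}$. A \emph{safe extension} of $w$ is a word obtained from $w$ by
passing repeatedly to a safe child.
\end{definition}

\begin{lemma}\label{lem:safe}
Every word has at most three children that are not safe. If $u$ is a safe extension of $w$ of length
$n\ge2|w|+2m$ and $\xi\in I_u$, then
\begin{enumerate}[(1)]
\item $|\xi-p/q|\ge1/(4b^{2m}q^2)$ for every fraction with $b^{|w|}<4q^2\le b^{n-m}$;
\item $\max\{b^{n/2}|q\xi-p|,\ b^{-n/2}q\}\ge1/(2b^m)$ for every fraction $p/q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fractions with $4q^2\le b^j$ are at least $4b^{-j}$ apart. So at most one of them lies within
$b^{-j}$ of the interval of a given word of length $j$. The open interval of radius $b^{-j-m}$ about
that fraction meets the intervals of at most three children. This proves the first assertion.

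For (1), let $j$ be the least of $|w|,|w|+m,\dots,n-m$ such that $4q^2\le b^j$. Then $b^{j-m}<4q^2$,
and $|\xi-p/q|\ge b^{-j-m}>1/(4b^{2m}q^2)$.

For (2) there are three cases. If $4q^2\le b^{|w|}$, the first entry is at least
$b^{n/2-|w|-m}\ge1$. If $4q^2>b^{n-m}$, the second entry exceeds $b^{-m/2}/2$. In the remaining case,
(1) shows that the product of the two entries is at least $1/(4b^{2m})$.
\end{proof}

\subsection{On Lattices}

\begin{notation}
Let $X=\SL_2(\R)/\SL_2(\Z)$ be the space of lattices of covolume $1$ in $\R^2$, and let $\nu$ be its
invariant probability measure. For $L\in X$, let $L^*$ be the set of its primitive vectors and
$\rho(L)$ the least maximum norm of a non-zero vector of $L$. For a smooth function $F$ on $X$, let
$\Sob(F)$ be the sum of the suprema of $|F|$ and of its derivatives
$|\frac{d}{d\theta}F(\exp(\theta Y)L)|_{\theta=0}|$, with $Y$ in a fixed basis of
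$\mathfrak{sl}_2(\R)$. We put
\[
g_t=\begin{pmatrix}t^{1/2}&0\\0&t^{-1/2}\end{pmatrix},\qquad
h_z=\begin{pmatrix}1&z\\0&1\end{pmatrix},
\]
\[
L(\xi,t)=g_th_\xi\Z^2=\bigl\{\bigl(t^{1/2}(q\xi-p),\,t^{-1/2}q\bigr):p,q\in\Z\bigr\},\qquad
L_w=L(x_w,b^{|w|}).
\]
\end{notation}

Since $g_th_zg_t^{-1}=h_{tz}$, we have
\begin{equation}\label{eq:cocycle}
L(x_w+b^{-|w|}z,\,t)=g_{t/b^{|w|}}\,h_z\,L_w .
\end{equation}
In particular, if $\xi\in I_w$ then $\rho(L(\xi,b^{|w|}))$ and $\rho(L_w)$ differ by a factor of at
most $2$. If $u$ extends $w$ by one digit then $\rho(L_u)\ge\rho(L_w)/(2\sqrt b)$.

The only deep result that we use is the following. It holds for every self-similar measure on $\R$
that is not a point mass, and we state it for $\mu$.

\begin{citedtheorem}[\citealp{BHZ24}]\label{thm:BHZ}
There is $\omega\in(0,1]$ such that for every $L\in X$, every $t>1$ and every smooth $F$ with
$\Sob(F)<\infty$,
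\[
\int F(g_th_zL)\,d\mu(z)=\int F\,d\nu+O\bigl(\rho(L)^{-2}\,\Sob(F)\,t^{-\omega}\bigr).
\]
\end{citedtheorem}

Their statement has the reciprocal of the injectivity radius at $L$, which is $\ll\rho(L)^{-2}$. By
\eqref{eq:cocycle}, for every word $w$ and every $t>b^{|w|}$,
\begin{equation}\label{eq:equi}
\int F(L(\xi,t))\,d\mu_w(\xi)=\int F\,d\nu+O\bigl(\rho(L_w)^{-2}\,\Sob(F)\,(t/b^{|w|})^{-\omega}\bigr).
\end{equation}
From now on $\kappa=2(1+\omega)/\omega^2$. Note that $\kappa\ge4/\omega$.

For a function $f$ on $\R^2$ let $\widehat f(L)=\sum_{\bv\in L^*}f(\bv)$. The first assertion of the
next lemma is the mean value theorem of \citet{Sie45}. The second is a form of the second moment
computation of \citet{Sch60}.

\begin{lemma}\label{lem:siegel}
If $f\ge0$ is measurable, then $\int\widehat f\,d\nu=\zeta(2)^{-1}\int_{\R^2}f$. If moreover $R$ is a
compact convex set, symmetric about the origin, on which $f$ vanishes, then
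\[
\int\widehat f(L)\;\#(L^*\cap R)\,d\nu(L)\le\area(R)\int\widehat f\,d\nu .
\]
\end{lemma}

\begin{proof}
For $\bv\ne0$ let $\bv'$ be the vector orthogonal to $\bv$ with $\det(\bv,\bv')=1$. The lattices
with $\bv\in L^*$ are $L=\Z\bv+\Z(\bv'+\theta\bv)$ for $\theta\in\R/\Z$. The unfolding that proves
Siegel's theorem turns summation over $\bv\in L^*$ followed by integration against $\nu$ into
integration against $\zeta(2)^{-1}d\bv\,d\theta$. So it suffices to show, for each $\bv\notin R$, that
the mean of $\#(L^*\cap R)$ over $\theta$ is at most $\area(R)$.

Let $\varphi(y)$ be the length of $\{x:x\bv+y\bv'\in R\}$. This function is even and concave on its
support, so it is non-increasing in $|y|$. Its integral is $\area(R)$. A primitive vector other than
$\pm\bv$ has the form $(i+k\theta)\bv+k\bv'$ with integers $i$ and $k\ne0$. For fixed $k$, the mean
number of vectors of this form in $R$ is $\varphi(k)$, and $\sum_{k\ne0}\varphi(k)\le\int\varphi$.
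\end{proof}

Fix a smooth function $\chi:\R^2\to[0,1]$ that equals $1$ on $[-1,1]^2$ and vanishes outside
$[-2,2]^2$. For $0<r<1/3$ put
\[
G_r(L)=\sum_{\bv\in L^*}\chi(\bv/r).
\]
Two vectors of $L$ of norm at most $2r$ have determinant at most $8r^2<1$, so they are collinear.
Hence the sum has at most two non-zero terms. As dilations commute with $\SL_2(\R)$, it follows that
$\Sob(G_r)\ll1$, uniformly in $r$. Also $G_r(L)\ge1$ when $\rho(L)\le r$, and
$\int G_r\,d\nu\le16r^2$.

The next lemma finds a fraction of prescribed size at a prescribed distance, with no good
approximation before it. The event we want is rarer than the events we must exclude, so a union
bound does not suffice. We need to decorrelate two visits to the cusp, as in the proofs of
Khintchine's theorem on fractals by \citet{KhaLut23} and \citet{BHZ24}.

\begin{lemma}\label{lem:hit}
For $0<\eps<1/10$ there is $c_\eps>0$ with the following property. Let $0<\rho_0\le1$, and let $A$ be
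sufficiently large in terms of $\eps$ and $\rho_0$. Let $w$ be a word of length $n$ with
$\rho(L_w)\ge\rho_0$, and let $Q$ satisfy $A^\kappa\le Q^2/b^n\le A^{\kappa+1}$. Let $\Omega$ be the set
of $\xi\in K_w$ for which there is a fraction $p/q$ such that
\begin{enumerate}[(1)]
\item $(1-\eps)Q\le q\le Q$ and $1-2\eps\le AQ^2|\xi-p/q|\le1-\eps$;
\item $|\xi-p'/q'|\ge1/(bA^{1/4}q'^2)$ for every fraction with $\rho_0b^{n/2}\le q'<q$.
\end{enumerate}
Then $\mu_w(\Omega)\ge c_\eps/A$.
\end{lemma}

\begin{proof}
In this proof implied constants may depend on $\eps$ and $\rho_0$, but not on $A$, $w$ or $Q$. Put
$t=AQ^2$ and $r=A^{-1/8}$. Fix a smooth non-zero function $f:\R^2\to[0,1]$ with compact support in
\[
\{(x,y):1-\eps<y<1,\ (1-2\eps)y<x<(1-\eps)y\},
\]
and let $F(L)=\sum_{\bv\in L^*}f(A^{1/2}\bv)$. By the collinearity of short vectors, this sum has at
most one non-zero term. So $0\le F\le1$ and $\Sob(F)\ll1$. By Lemma~\ref{lem:siegel}, the mean
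$E=\int F\,d\nu$ equals $2c_\eps/A$ for a constant $c_\eps>0$. Write $\Phi(\xi)=F(L(\xi,t))$. By
\eqref{eq:equi},
\begin{equation}\label{eq:total}
\int\Phi\,d\mu_w=E+O(A^{-2}).
\end{equation}
Let $J$ be the set of integers $j$ with $b^n\le b^j\le Q^2$. It has $O(\log A)$ elements. For
$j\in J$ let
\[
B_j=\{\xi\in K_w:\rho(L(\xi,b^j))<r\}.
\]

\emph{A sufficient condition.} Suppose that $\xi\in K_w$ lies in no $B_j$ and that $\Phi(\xi)>0$. We
show that $\xi\in\Omega$. If $\bv$ is the vector of $L(\xi,t)$ given by $(p,q)$, then
$A^{1/2}\bv=(AQ(q\xi-p),\,q/Q)$. So $\Phi(\xi)>0$ provides a fraction $p/q$ satisfying (1). Put
$H=bA^{1/4}$ and suppose that $p'/q'$ violates (2). Then
\[
\frac1{qq'}\le\Bigl|\frac pq-\frac{p'}{q'}\Bigr|<\frac1{Hq'^2}+\frac1{AQ^2}\le\frac1{Hq'^2}+\frac1{2qq'},
\]
so $q'<2q/H$. For large $A$ this gives $b^n\le Hq'^2\le Q^2$. Thus the integer $j$ with
$b^j\le Hq'^2<b^{j+1}$ belongs to $J$. Both coordinates of the vector of $L(\xi,b^j)$ given by
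$(p',q')$ are less than $(b/H)^{1/2}=r$ in absolute value. So $\xi\in B_j$, a contradiction.

Since $\Phi\le1$, by \eqref{eq:total} it now suffices to show that the integral of $\Phi$ over
$\bigcup_jB_j$ is $o(E)$ as $A\to\infty$. Call $j\in J$ \emph{late} if $t/b^j\le A^{2/\omega}$, and
\emph{early} otherwise.

\emph{Late times.} For late $j$ let $F_j(L)=F(L)\,G_r(g_{b^j/t}L)$. Then $\Phi(\xi)\le F_j(L(\xi,t))$
on $B_j$. Conjugation by $g_{b^j/t}$ has norm $\ll t/b^j$ on $\mathfrak{sl}_2(\R)$, so
$\Sob(F_j)\ll A^{2/\omega}$. We have $G_r(g_{b^j/t}L)\le\#(L^*\cap R)$ for the rectangle
$R=g_{t/b^j}[-2r,2r]^2$, whose area is $16r^2$. Since $b^j\le Q^2$, the second coordinate is at most
$2rA^{-1/2}$ on $R$, so $f(A^{1/2}\,\cdot)$ vanishes on $R$. Lemma~\ref{lem:siegel} gives
$\int F_j\,d\nu\le16r^2E$. By \eqref{eq:equi} and the choice of $\kappa$,
\[
\int_{B_j}\Phi\,d\mu_w\le16r^2E+O(A^{2/\omega-\omega\kappa})=16r^2E+O(A^{-2}).
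\]
The sum over the late $j$ is therefore $o(E)$.

\emph{Early times.} The early times form an initial segment of $J$. Consider the words $u$ extending
$w$ such that $|u|$ is early and $\rho(L_u)<2r$, and let $U$ be the set of those that have no shorter
prefix of the same kind. If $j$ is early, then $B_j\subseteq\bigcup_{u\in U}K_u$. For large $A$ we have
$w\notin U$. So, by minimality, $\rho(L_u)\ge r/\sqrt b$ for every $u\in U$, and \eqref{eq:equi} gives
\[
\int\Phi\,d\mu_u\le E+O(r^{-2}A^{-2})\le2E .
\]
The sets $K_u$ for $u\in U$ overlap in at most finitely many points. Hence the early times contribute
at most $2E\,\mu_w(\bigcup_{u\in U}K_u)$.

To bound this measure, take $u\in U$, $j=|u|$ and $\xi\in K_u$. Then $\rho(L(\xi,b^j))<4r$, so there is
a fraction $p'/q'$ with
\[
b^{j/2}|q'\xi-p'|<4r\qquad\text{and}\qquad b^{-j/2}q'<4r .
\]
Consequently $q'\le Q$ and $|\xi-p'/q'|<16r^2/q'^2$. The vector of $L(\xi,b^n)$ given by $(p',q')$
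has norm at least $\rho_0/2$, while its first coordinate is less than $4r<\rho_0/2$ in absolute value.
So $q'\ge\rho_0b^{n/2}/2$. Apply Lemma~\ref{lem:near} with $\gamma=16r^2$ to the $O(\log A)$ dyadic
ranges that contain the possible values of $q'$. It gives
$\mu_w(\bigcup_{u\in U}K_u)\ll r^{2s}\log A$, so the early times also contribute $o(E)$.
\end{proof}

The matching upper bound on dimension is known \citep[see][]{HeLia26}. Its proof is short, and we
include it.

\begin{lemma}\label{lem:upper}
If $\psi$ is an approximation function with $\lambda(\psi)\le2+\omega$, then
$\dim(K\cap W(\psi))\le s+2/\lambda(\psi)-1$.
\end{lemma}

\begin{proof}
We may assume $\lambda(\psi)>2$. Let $0<\tau<\lambda(\psi)-2$, so that $\psi(q)\le q^{-2-\tau}$ for
large~$q$. Let $Q$ be a large power of $2$, let $t=Q^{2+\tau}$, and let $j$ be least with $b^j\ge t$.
Consider the words $u$ of length $j$ such that $I_u$ is within $1/t$ of a fraction with $Q\le q<2Q$.
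Every $\xi$ in such an interval satisfies $\rho(L(\xi,t))\le r$, where $r=4Q^{-\tau/2}$. By
Theorem~\ref{thm:BHZ} applied to $G_r$, these intervals have total $\mu$-measure
$\ll r^2+t^{-\omega}\ll Q^{-\tau}$. So there are $\ll t^sQ^{-\tau}=t^{s-\tau/(2+\tau)}$ of them, each of
length at most $1/t$. Every point of $K\cap W(\psi)$ is covered in this way for infinitely many $Q$.
Hence the dimension is at most $s-\tau/(2+\tau)$. Let $\tau$ increase to $\lambda(\psi)-2$.
\end{proof}

\subsection{On Fractions in a Cantor Set}

In this subsection the digit system is prime. We first show that a single denominator serves for all
small distances.

\begin{lemma}\label{lem:period}
Suppose that $[0,\delta_0]\subseteq K-K$ for some $\delta_0>0$, and let $\eps>0$. There is a positive
integer $V$, coprime to $b$, such that for every $\delta\in(0,\delta_0]$ there are a fraction $y\in K$
with denominator $V$ and a point $z\in K$ satisfying $|(y-z)-\delta|\le\eps\delta$.
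\end{lemma}

\begin{proof}
Choose $\ell$ with $b^{-\ell}\le\eps\delta_0/b$. Take a periodic sequence of digits from $D$ in which
every word of length $\ell$ occurs. It represents a fraction whose denominator $V$ is coprime to $b$.
Shifting the sequence multiplies this fraction by $b$ modulo $1$. So all the shifts represent fractions
in $K$ with the same denominator $V$.

Given $\delta$, choose $i\ge0$ with $\delta_0/b<b^i\delta\le\delta_0$ and write $b^i\delta=\alpha-\beta$
with $\alpha,\beta\in K$. Let $y$ be represented by a shift whose digits in positions
$i+1,\dots,i+\ell$ are the first $\ell$ digits of~$\alpha$. Let $z$ have the first $i$ digits of $y$,
followed by the digits of $\beta$. Then $y-z$ differs from $b^{-i}(\alpha-\beta)=\delta$ by at most
$b^{-i-\ell}\le\eps\delta$.
\end{proof}

Next we attach a long preperiod to $y$. Lemma~\ref{lem:near} controls the approximations of the
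resulting fraction that have small denominator. For large denominators we use congruences.

\begin{lemma}\label{lem:preperiod}
For $0<\eta\le1$ there is $N_*$ with the following property. Let $w$ be a word with $|w|\ge N_*$, let
$y\in K$ be a fraction whose denominator $V$ is coprime to $b$, and let $n$ be sufficiently large in
terms of $\eta$, $|w|$ and $V$. Then for at least a quarter of the extensions $u$ of $w$ of length $n$,
the number $x=x_u+b^{-n}y$ has denominator exactly $Vb^n$ and
\begin{equation}\label{eq:clean}
|x-p'/q'|>q'^{\,-2-\eta}\qquad\text{for every fraction with }\ b^{|w|/2}<q'<Vb^n .
\end{equation}
\end{lemma}

\begin{proof}
Write $y=a/V$, $q=Vb^n$ and $x=P/q$, where $P=V\cdot b^nx_u+a$. Here $b^nx_u$ is the integer whose
digits in base $b$ form the word $u$. The integer $P$ is coprime to $V$, and it is divisible by $b$ for
at most one value of the last digit of $u$. So $P/q$ is in lowest terms for at least half of the words.
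We show that those among them that violate \eqref{eq:clean} make up at most a quarter of all the words.
Divide the values of $q'$ into ranges $[Q,2Q)$ with $Q=2^kb^{|w|/2}$ and $k\ge0$.

\emph{Ranges with $Q\le b^{n/3}$.} If \eqref{eq:clean} fails in such a range, then all of $I_u$ lies
within $Q^{-2-\eta}+b^{-n}\le2Q^{-2-\eta}$ of $p'/q'$. By Lemma~\ref{lem:near} this happens for a
proportion $\ll Q^{-\eta s}$ of the words. If $N_*$ is large enough in terms of $\eta$, the sum over
these ranges is at most $1/8$.

\emph{Ranges with $Q>b^{n/3}$.} Put $\ell=\lfloor\eta n/4\rfloor$. Suppose that $P/q$ is in lowest
terms and that $p'/q'$, in such a range, violates \eqref{eq:clean}. As $q'<q$, the integer
$e=q'P-p'q$ satisfies
\[
0<|e|\le qQ^{-1-\eta}.
\]
Let $b^i=\gcd(q',b^n)$. Then $b^i$ divides $e$, so $b^i<Vb^{2n/3}$. For large $n$ it follows that
$i+\ell<n$. In particular $q_1=q'/b^i$ is coprime to $b$. With $e_1=e/b^i$ we have
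\[
q_1P\equiv e_1\pmod{b^{n-i}} .
\]
We say that $u$ has type $(Q,i)$. Let $\tilde u$ be another word of the same type, with corresponding
integers $\tilde P$, $\tilde q_1$ and $\tilde e_1$, and put $\Delta=e_1\tilde q_1-\tilde e_1q_1$. Then
\[
\Delta\equiv q_1\tilde q_1(P-\tilde P)\pmod{b^{n-i}}
\]
and, for large $n$,
\[
|\Delta|\le4Vb^{n-2i}Q^{-\eta}<4Vb^{n-i-\eta n/3}<b^{n-i-\ell}.
\]
Suppose that $u$ and $\tilde u$ have the same last $n-i-\ell$ digits. Then $b^{n-i-\ell}$ divides
$P-\tilde P$, hence also $\Delta$, and so $\Delta=0$. Since $q_1$, $\tilde q_1$ and $V$ are coprime to
$b$, the congruence now shows that $u$ and $\tilde u$ have the same last $n-i$ digits.

Thus, among the words of one type, the digits in positions $i+1,\dots,i+\ell$ are determined by the
later digits. At least $\ell-|w|$ of these positions lie beyond $w$. So the words of one type make up a
proportion at most $(\#D)^{|w|-\ell}$ of all the extensions. For large $n$ there are $O(n^2)$ types, and
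together they make up at most $1/8$.
\end{proof}

\subsection{On Self-Similar Sets}

The following reduction is well known; compare \citet{PerShm09}.

\begin{lemma}\label{lem:subsystem}
Let $K$ be a self-similar set with more than one point and let $\sigma<\dim K$. Then $K$ contains an
integer translate of the Cantor set of a digit system of dimension greater than $\sigma$.
\end{lemma}

\begin{proof}
The set $K$ has positive dimension, so it contains a point that is not an integer. Near that point it
contains a similar copy of itself lying between two consecutive integers. We may therefore assume that
$K\subset(0,1)$.

Suppose that $K$ is generated by $l$ similarities, whose ratios are at least $r_0$ in absolute value.
For small $r$, consider the compositions $\phi$ whose ratio has absolute value in $[r_0r,r)$. The
intervals $\phi([0,1])$ cover $K$ and lie in $[0,1]$. The signed ratios take $O(\log^l(1/r))$ values.
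For each value choose a maximal disjoint family of the corresponding intervals. When tripled, all the
chosen intervals together cover $K$, so there are at least $r^{-\dim K+o(1)}$ of them. Hence one family
has $M\ge r^{-\dim K+o(1)}$ members. The $M^2$ compositions of two of its maps have the form
$z\mapsto(z+d)/b$ with a common $b\le(r_0r)^{-2}$, and they send $[0,1]$ to disjoint subintervals of
$[0,1]$. They define a digit system whose Cantor set lies in $K$ and has dimension at least
$\dim K-o(1)$.
\end{proof}

\section{Proofs of Theorems}

\subsection{Tools}

Fix a digit system and an approximation function $\psi$.

\begin{definition}
An extension $w'$ of a word $w$ is an \emph{$\eps$-step} from $w$ if the following holds for every
$\xi\in K_{w'}$. All the fractions with $b^{|w|}<q^2\le b^{|w'|}$ satisfy
$|\xi-p/q|\ge(1-\eps)\psi(q)$, and at least one of them satisfies $|\xi-p/q|<\psi(q)$.
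\end{definition}

\begin{lemma}\label{lem:step}
Let $0<\eps<1/10$, let $w$ be a word, and let $\xi_0$ be given by a sequence of digits that begins
with $w$. Let $p/q$ be a fraction with $q^2>b^{|w|}$. Suppose that
\begin{enumerate}[(a)]
\item $(1-5\eps)\psi(q)\le|\xi_0-p/q|\le(1-\eps)\psi(q)$;
\item $|\xi_0-p'/q'|\ge2\psi(q')$ for every fraction with $b^{|w|/2}<q'<q$;
\item $q'^2\psi(q')\le\eps/(8b)$ for every $q'\ge q$.
\end{enumerate}
If $\eps\psi(q)/(2b)\le b^{-N}<\eps\psi(q)$, then the first $N$ digits of $\xi_0$ form a
$6\eps$-step from $w$.
\end{lemma}

\begin{proof}
By (c), $b^{|w|}<q^2<b^N$. Let $\xi\in K$ have the same first $N$ digits as $\xi_0$, so that
$|\xi-\xi_0|<\eps\psi(q)$. By (a),
\[
(1-6\eps)\psi(q)<|\xi-p/q|<\psi(q).
\]
Let $p'/q'$ be any other fraction with $b^{|w|}<q'^2\le b^N$. If $q'<q$, then (b) and the monotonicity
of $\psi$ give $|\xi-p'/q'|\ge\psi(q')$. Suppose that $q'\ge q$. By the choice of $N$ and by (c),
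\[
qq'\psi(q)\le\bigl(2b\,q^2\psi(q)/\eps\bigr)^{1/2}\le1/2 .
\]
Therefore
\[
\Bigl|\xi-\frac{p'}{q'}\Bigr|\ge\frac1{qq'}-\psi(q)\ge\frac1{2qq'}\ge\frac1{2q'^2}\ge\psi(q').\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:limit}
Let $N_0\ge1$ and $N_k\ge2N_{k-1}$, and let $\eps_k\to0$. Let $w_0,w_1,\dots$ be random words of
lengths $N_0,N_1,\dots$ such that each $w_k$ is a $6\eps_k$-step from $w_{k-1}$. Then the point $\xi$
of $\bigcap_kK_{w_k}$ always belongs to $\Exact(\psi)$. Suppose in addition that there are constants
$C\ge1$ and $\sigma\ge0$ such that
\begin{equation}\label{eq:spread}
\Pr(w_k\text{ begins with }u\mid w_{k-1})\le C\,b^{-\sigma(|u|-N_{k-1})}
\end{equation}
for all $k\ge1$ and all words $u$ with $N_{k-1}\le|u|\le N_k$. Then
$\dim(K\cap\Exact(\psi))\ge\sigma$.
\end{lemma}

\begin{proof}
Each step provides a new solution of $|\xi-p/q|<\psi(q)$. If $c<1$, the steps with $6\eps_k\le1-c$
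provide no solution of $|\xi-p/q|<c\psi(q)$. So the solutions of this inequality have bounded
denominators, and there are finitely many. Hence $\xi\in\Exact(\psi)$.

Let $N_{k-1}\le j\le N_k$. By \eqref{eq:spread}, a given word of length $j$ is a prefix of $w_k$ with
probability at most $C^kb^{-\sigma(j-N_0)}$. Also $k\le1+\log_2j$. An interval of length $b^{-j}$ meets
at most three intervals $I_u$ with $|u|=j$, so it contains $\xi$ with probability at most
$b^{-(\sigma-o(1))j}$. The mass distribution principle gives the bound on dimension.
\end{proof}

In both constructions below, $\eps_k=1/(10+k)$. The numerical parameters of stage $k$ depend on the
length of $w_{k-1}$ and not on its digits, so the lengths $N_k$ are not random.

\subsection{Proof of Theorem~\ref{thm:slow}}

\begin{againSlow}
For every digit system, with Cantor set $K$ of dimension $s$, there is $\lambda_0>2$ such that every
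approximation function $\psi$ with $\lambda(\psi)<\lambda_0$ satisfies
$\dim(K\cap\Exact(\psi))=s+2/\lambda(\psi)-1$.
\end{againSlow}

Let $\lambda_0=2+s/(\kappa+1)$. Since $\lambda_0\le2+\omega$, the upper bound is
Lemma~\ref{lem:upper}. For the lower bound, fix $\tau$ with
\[
\lambda(\psi)-2<\tau\le\frac{s}{\kappa+1},\qquad\text{and put}\qquad\sigma_0=s-\frac{\tau}{2+\tau}>0 .
\]
Fix $\sigma$ with $0<\sigma<\sigma_0$. We show that the dimension is at least $\sigma$. This suffices,
because $\tau$ can be arbitrarily close to $\lambda(\psi)-2$. Choose the integer $m$ in the definition
of safe children so large that the number $s_m$ given by $b^{ms_m}=(\#D)^m-3$ satisfies
\begin{equation}\label{eq:m}
s-s_m<\sigma_0-\sigma .
\end{equation}
In particular $s_m>\sigma$. Put $\rho_0=1/(2b^m)$.

Call a positive integer $Q$ a \emph{record} if
\begin{equation}\label{eq:record}
\psi(q)\le\psi(Q)\,(Q/q)^{2+\tau}\qquad\text{for all }q\le Q .
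\end{equation}
There are infinitely many records, because $q^{2+\tau}\psi(q)$ is unbounded.

\medskip\noindent\emph{Initial stage.} Let $w_0$ be a word whose length $N_0\ge1$ is so large that
$q^2\psi(q)\le1/(8b^{2m})$ whenever $q^2>b^{N_0}$.

\medskip\noindent\emph{Stage $k$.} Write $w=w_{k-1}$ and $\eps=\eps_k$. Take a record $Q$, large enough
for everything that follows. Implied constants may now depend on $\psi$, $m$, $\eps$ and $|w|$, but not
on $Q$. Put
\[
A=\frac1{Q^2\psi(Q)} .
\]
Then $A$ tends to infinity with $Q$, and \eqref{eq:record} with $q=1$ gives $A\ll Q^\tau$. Let $n$ be
the largest integer congruent to $|w|$ modulo $m$ such that $b^n\le Q^2A^{-\kappa}$. Let $N_k$ be the
least integer with $b^{-N_k}<\eps\psi(Q)$. For large $Q$,
\begin{equation}\label{eq:sizes}
A^\kappa\le Q^2/b^n\le A^{\kappa+1},\qquad b^n\gg Q^{2-\kappa\tau}\ge Q,\qquad
Q^2<b^{N_k}\ll Q^{2+\tau},
\end{equation}
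and so $N_k>n\ge2|w|+2m$. We make two random choices.
\begin{enumerate}[(1)]
\item Starting from $w$, pass repeatedly to a uniformly chosen safe child until a word $w'$ of length
$n$ is reached. By Lemma~\ref{lem:safe}(2), $\rho(L_{w'})\ge\rho_0$.
\item Let $\Omega\subseteq K_{w'}$ be the set given by Lemma~\ref{lem:hit} for $w'$, $A$ and $Q$.
Continue $w'$ with independent uniform digits, conditioned on the event that the resulting point
$\xi_0$ lies in $\Omega$.
\end{enumerate}
Let $w_k$ consist of the first $N_k$ digits obtained.

\medskip
We first check that $w_k$ is a $6\eps$-step from $w$, by Lemma~\ref{lem:step}. Let $p/q$ be a fraction
witnessing that $\xi_0\in\Omega$. As $q\ge(1-\eps)Q$, both $q^2>b^{|w|}$ and condition (c) hold for
large $Q$. By monotonicity and \eqref{eq:record},
\[
\psi(Q)\le\psi(q)\le(1-\eps)^{-3}\psi(Q)\le2\psi(Q).
\]
Since $1/(AQ^2)=\psi(Q)$, this gives condition (a) and the required bounds on $b^{-N_k}$.

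For condition (b), let $b^{|w|/2}<q'<q$. If $4q'^2\le b^{n-m}$, then (b) follows from
Lemma~\ref{lem:safe}(1) and the choice of $N_0$. Otherwise $q'\ge\rho_0b^{n/2}$, and so
$Q/q'\le A^{(\kappa+1)/2}/\rho_0$. As $\tau(\kappa+1)\le1$, \eqref{eq:record} gives, for large $A$,
\[
2\psi(q')\le\frac{2\,(Q/q')^\tau}{Aq'^2}\le\frac{2}{\rho_0A^{1/2}q'^2}\le\frac1{bA^{1/4}q'^2}.
\]
Now (b) follows from Lemma~\ref{lem:hit}(2).

It remains to prove \eqref{eq:spread}, which we do with $C=(\#D)^m$. Let $u$ be an extension of $w$ of
length $j\le N_k$, and let $\pi(u)$ be the probability, given $w$, that $w_k$ begins with $u$. If
$j\le n$, then Lemma~\ref{lem:safe} gives
\begin{equation}\label{eq:filler}
\pi(u)\le\bigl((\#D)^m-3\bigr)^{-\lfloor(j-|w|)/m\rfloor}\le C\,b^{-s_m(j-|w|)}\le C\,b^{-\sigma(j-|w|)} .
\end{equation}
Suppose that $j>n$ and that the prefix $w'$ of $u$ of length $n$ was selected in the first choice. By
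Lemma~\ref{lem:near}, applied with $\gamma=1/A$ and with $(1-\eps)Q$ in place of $Q$,
\[
\mu_u(\Omega)\ll A^{-s}\max\{1,b^j/Q^2\}^s .
\]
On the other hand $\mu_{w'}(\Omega)\gg1/A$. The second choice continues $w'$ to $u$ with probability
$b^{-s(j-n)}\mu_u(\Omega)/\mu_{w'}(\Omega)$. Combining this with the bound $\pi(w')\ll b^{-s_mn}$ from
\eqref{eq:filler}, we get
\[
\pi(u)\ll b^{(s-s_m)j}\,M_j,\qquad\text{where}\quad M_j=A^{1-s}\min\{b^j,Q^2\}^{-s}.
\]
We claim that $M_j\ll b^{-\sigma_0j}$. If $b^j>Q^2$, then by \eqref{eq:sizes}
\[
M_j\ll Q^{\tau(1-s)-2s}=Q^{-(2+\tau)\sigma_0}\ll b^{-\sigma_0N_k}\le b^{-\sigma_0j}.
\]
If $b^j\le Q^2$, we use the inequality $(1-s)(2+\tau)\le2-\kappa\tau$, which holds because
$\tau(\kappa+1)\le s$. With \eqref{eq:sizes} it gives
\[
A^{1-s}\ll Q^{\tau(1-s)}\le Q^{(2-\kappa\tau)\tau/(2+\tau)}\ll b^{n\tau/(2+\tau)}\le b^{(s-\sigma_0)j},
\]
and the claim follows. Since $j>n$ and $n$ tends to infinity with $Q$, the strict inequality
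\eqref{eq:m} absorbs the implied constant. Thus $\pi(u)\le b^{-\sigma j}$ for large $Q$. This proves
\eqref{eq:spread}, and Lemma~\ref{lem:limit} gives $\dim(K\cap\Exact(\psi))\ge\sigma$.\qed

\subsection{Proof of Theorem~\ref{thm:fast}}

\begin{againFast}
Let $K$, of dimension $s$, be the Cantor set of a prime digit system, and suppose that $K-K$ is a
neighborhood of $0$. For every approximation function $\psi$ with $2<\lambda(\psi)\le\infty$, the set
$K\cap\Exact(\psi)$ is uncountable and has dimension at least $s/\lambda(\psi)$.
\end{againFast}

Fix $\delta_0>0$ with $[0,\delta_0]\subseteq K-K$ and $\eta\in(0,1]$ with $2+\eta<\lambda(\psi)$. If
$\lambda(\psi)=\infty$, put $\sigma=0$. Otherwise fix $\sigma$ with $0<\sigma<s/\lambda(\psi)$, and fix
$\lambda'>\lambda(\psi)$ with $\sigma\lambda'<s$. In this case, for every positive integer $V$ there
are arbitrarily large $n$ such that
\begin{equation}\label{eq:order}
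\psi(Vb^n)\ge b^{-\lambda'n}.
\end{equation}
To see this, take $q$ along a sequence that realizes $\lambda(\psi)$, let $n$ be largest with
$Vb^n\le q$, and use $\psi(Vb^n)\ge\psi(q)$.

\medskip\noindent\emph{Initial stage.} Let $w_0$ be a word whose length $N_0\ge1$ is at least the
number $N_*$ of Lemma~\ref{lem:preperiod}, and so large that $3\psi(q)\le q^{-2-\eta}$ whenever
$q^2>b^{N_0}$.

\medskip\noindent\emph{Stage $k$.} Write $w=w_{k-1}$ and $\eps=\eps_k$. Let $V$ be given by
Lemma~\ref{lem:period} for $\eps$. Take $n\ge2|w|$, large enough for everything that follows, and
satisfying \eqref{eq:order} if $\lambda(\psi)$ is finite. Put
\[
q=Vb^n,\qquad\delta=(1-3\eps)\,b^n\psi(q),
\]
and let $N_k$ be the least integer with $b^{-N_k}<\eps\psi(q)$. For large $n$ we have $N_k>n$ and
$\delta\le\delta_0$. Let $y$ and $z$ be given by Lemma~\ref{lem:period} for this $\delta$. Choose $w'$
uniformly among the extensions of $w$ of length $n$ that satisfy the conclusion of
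Lemma~\ref{lem:preperiod} for $y$. Put
\[
\frac pq=x_{w'}+b^{-n}y,\qquad\xi_0=x_{w'}+b^{-n}z .
\]
The digits of $\xi_0$ are those of $w'$ followed by those of $z$. Let $w_k$ consist of the first $N_k$
of them.

\medskip
We check the hypotheses of Lemma~\ref{lem:step}. By the choice of $w'$, the fraction $p/q$ is in
lowest terms. The inequality $q^2>b^{|w|}$ and condition (c) hold for large $n$. The distance
$|\xi_0-p/q|=b^{-n}|y-z|$ lies between $(1-\eps)(1-3\eps)\psi(q)$ and $(1+\eps)(1-3\eps)\psi(q)$, which
gives (a). If $b^{|w|/2}<q'<q$, then by \eqref{eq:clean}
\[
|\xi_0-p'/q'|\ge q'^{\,-2-\eta}-\psi(q)\ge3\psi(q')-\psi(q'),
\]
which is (b). So $w_k$ is a $6\eps$-step from $w$.

The word $w'$ is uniform in a set of at least $b^{s(n-|w|)}/4$ words. Hence, given $w$, a word of
length $j$ is a prefix of $w_k$ with probability at most
\[
4\,b^{-s(\min\{j,n\}-|w|)} .
\]
For $j\le n$, and for all $j$ if $\sigma=0$, this gives \eqref{eq:spread} with $C=4$. In the remaining
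case, \eqref{eq:order} gives $b^{N_k}\le b^{1+\lambda'n}/\eps$. Since $\sigma\lambda'<s$, for large $n$
the probability is at most $b^{-\sigma N_k}\le b^{-\sigma j}$.

By Lemma~\ref{lem:limit}, every outcome of the construction lies in $K\cap\Exact(\psi)$, and this set
has dimension at least $\sigma$. Letting $\sigma$ increase to $s/\lambda(\psi)$ gives the stated bound.
Finally, each stage offers at least two choices, and a point has at most two sequences of digits. So
the set is uncountable, also when $\lambda(\psi)=\infty$.\qed

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{againMain}
For every approximation function $\psi$, the middle-third Cantor set $\Cantor$ contains uncountably
many elements of $\Exact(\psi)$. Moreover, with $s=\log2/\log3$ and $\lambda=\lambda(\psi)$, the
dimension of $\Cantor\cap\Exact(\psi)$ is at least $s/\lambda$, and it equals $s+2/\lambda-1$ when
$\lambda$ is less than an absolute constant $\lambda_0>2$.
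\end{againMain}

The set $\Cantor$ is the Cantor set of the prime digit system $(3,\{0,2\})$. Its differences are the
sums $2\sum_ie_i3^{-i}$ with $e_i\in\{-1,0,1\}$, so $\Cantor-\Cantor=[-1,1]$. The formula for
$\lambda<\lambda_0$ is Theorem~\ref{thm:slow}. For $\lambda=2$ it gives dimension $s$, which implies
the other two assertions. For $\lambda>2$ they follow from Theorem~\ref{thm:fast}.\qed

\subsection{Proof of Theorem~\ref{thm:crit}}

\begin{againCrit}
The Cantor set $K$ of a prime digit system meets $\Exact(\psi)$ for every approximation function
$\psi$ if and only if $K-K$ is a neighborhood of $0$.
\end{againCrit}

If $K-K$ is a neighborhood of $0$, apply Theorem~\ref{thm:slow} when $\lambda(\psi)=2$ and
Theorem~\ref{thm:fast} otherwise.

Suppose that it is not. We first find a gap in $K-K$ that recurs at every scale. For $k\ge0$,
\[
b^k(K-K)=Z_k+(K-K),\qquad\text{where}\quad Z_k=\Bigl\{\sum_{0\le i<k}e_ib^i:e_i\in D-D\Bigr\}\subset\Z .
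\]
The sets $Z_k$ increase with $k$, because $0\in D-D$. Since $K-K\subseteq[-1,1]$, the closed set
$b^k(K-K)\cap[-1,1]$ is determined by $Z_k\cap[-2,2]$. So these closed sets increase and are eventually
constant. They are symmetric, and by assumption none of them is $[-1,1]$. Hence there are
$0<\alpha<\beta<1$ such that $(\alpha,\beta)$ is disjoint from $b^k(K-K)$ for every $k\ge0$.

For each $q$, the fractions with denominator $q$ that lie outside $K$ are at a positive distance
$\delta(q)$ from $K$. Choose a non-decreasing sequence of non-negative integers $k(q)$ such that
\[
\psi(q)=\beta\,b^{-k(q)}\le\min\{\delta(q),q^{-3}\}.
\]
Then $\psi$ is an approximation function. Let $\xi\in K$ and $|\xi-p/q|<\psi(q)$. Then $p/q\in K$, so
$b^{k(q)}|\xi-p/q|$ belongs to $b^{k(q)}(K-K)$. This number is less than $\beta$, hence at most
$\alpha$. That is, $|\xi-p/q|\le(\alpha/\beta)\psi(q)$. It follows that
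$K\cap W(\psi)\subseteq W(c\psi)$ for any $c$ with $\alpha/\beta<c<1$, and $K\cap\Exact(\psi)$ is
empty.\qed

\subsection{Proof of Theorem~\ref{thm:self}}

\begin{againSelf}
If $K$ is a self-similar set with more than one point and $\psi$ is an approximation function with
$\lambda(\psi)=2$, then $\dim(K\cap\Exact(\psi))=\dim K$.
\end{againSelf}

Let $\sigma<\dim K$. By Lemma~\ref{lem:subsystem}, $K$ contains an integer translate of the Cantor set
$K'$ of a digit system with $\dim K'>\sigma$. By Theorem~\ref{thm:slow},
$\dim(K'\cap\Exact(\psi))=\dim K'$. The set $\Exact(\psi)$ is invariant under integer translations, so
$\dim(K\cap\Exact(\psi))>\sigma$.\qed

\begin{thebibliography}{99}

\bibitem[Bandi and de Saxc\'e(2023)]{BanSax23}
P.~Bandi and N.~de Saxc\'e.
Hausdorff dimension and exact approximation order in $\R^n$.
Preprint, 2023.

\bibitem[Becher and Slaman(2014)]{BecSla14}
V.~Becher and T.~A. Slaman.
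On the normality of numbers to different bases.
\emph{J. London Math. Soc.} 90 (2014), 472--494.

\bibitem[B\'enard, He and Zhang(2024)]{BHZ24}
T.~B\'enard, W.~He and H.~Zhang.
Khintchine dichotomy for self-similar measures.
arXiv:2409.08061, 2024.

\bibitem[Bugeaud(2003)]{Bug03}
Y.~Bugeaud.
Sets of exact approximation order by rational numbers.
\emph{Math. Ann.} 327 (2003), 171--190.

\bibitem[Bugeaud(2008)]{Bug08}
Y.~Bugeaud.
Diophantine approximation and Cantor sets.
\emph{Math. Ann.} 341 (2008), 677--684.

\bibitem[Bugeaud and Durand(2016)]{BugDur16}
Y.~Bugeaud and A.~Durand.
Metric Diophantine approximation on the middle-third Cantor set.
\emph{J. Eur. Math. Soc.} 18 (2016), 1233--1272.

\bibitem[Bugeaud and Moreira(2011)]{BugMor11}
Y.~Bugeaud and C.~G. Moreira.
Sets of exact approximation order by rational numbers III.
\emph{Acta Arith.} 146 (2011), 177--193.

\bibitem[He, Li and Wang(2026)]{HeLiWan26}
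Y.~He, B.~Li and B.~Wang.
Hausdorff dimension for exactly approximable matrices.
arXiv:2610.03442, 2026.

\bibitem[He and Liao(2026)]{HeLia26}
Y.~He and L.~Liao.
Hausdorff dimension of $\tau$-approximable points on self-similar sets in $\R^d$.
arXiv:2608.15686, 2026.

\bibitem[Jarn\'ik(1931)]{Jar31}
V.~Jarn\'ik.
\"Uber die simultanen diophantischen Approximationen.
\emph{Math. Z.} 33 (1931), 505--543.

\bibitem[Khalil and L\"uthi(2023)]{KhaLut23}
O.~Khalil and M.~L\"uthi.
Random walks, spectral gaps, and Khintchine's theorem on fractals.
\emph{Invent. Math.} 232 (2023), 713--831.

\bibitem[Kleinbock and Weiss(2005)]{KleWei05}
D.~Kleinbock and B.~Weiss.
Badly approximable vectors on fractals.
\emph{Israel J. Math.} 149 (2005), 137--170.

\bibitem[Kristensen, Thorn and Velani(2006)]{KTV06}
S.~Kristensen, R.~Thorn and S.~Velani.
Diophantine approximation and badly approximable sets.
\emph{Adv. Math.} 203 (2006), 132--169.

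\bibitem[Levesley, Salp and Velani(2007)]{LSV07}
J.~Levesley, C.~Salp and S.~Velani.
On a problem of K.~Mahler: Diophantine approximation and Cantor sets.
\emph{Math. Ann.} 338 (2007), 97--118.

\bibitem[Mahler(1984)]{Mah84}
K.~Mahler.
Some suggestions for further research.
\emph{Bull. Austral. Math. Soc.} 29 (1984), 101--108.

\bibitem[Peres and Shmerkin(2009)]{PerShm09}
Y.~Peres and P.~Shmerkin.
Resonance between Cantor sets.
\emph{Ergodic Theory Dynam. Systems} 29 (2009), 201--221.

\bibitem[Schmidt(1960)]{Sch60}
W.~M. Schmidt.
A metrical theorem in geometry of numbers.
\emph{Trans. Amer. Math. Soc.} 95 (1960), 516--529.

\bibitem[Schmidt(1961)]{Sch61}
W.~M. Schmidt.
\"Uber die Normalit\"at von Zahlen zu verschiedenen Basen.
\emph{Acta Arith.} 7 (1961/62), 299--309.

\bibitem[Siegel(1945)]{Sie45}
C.~L. Siegel.
A mean value theorem in geometry of numbers.
\emph{Ann. of Math.} 46 (1945), 340--347.

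\bibitem[Weiss(2001)]{Wei01}
B.~Weiss.
Almost no points on a Cantor set are very well approximable.
\emph{Proc. R. Soc. Lond. A} 457 (2001), 949--952.

\bibitem[Yu(2021)]{Yu21}
H.~Yu.
Rational points near self-similar sets.
arXiv:2101.05910, 2021.

\end{thebibliography}

\end{document}
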